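\documentclass[11pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[left=1in,top=1in,right=1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\twr}{twr}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\Pen}{Pen}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}

\title{Two-color Ramsey numbers for triples are not double exponential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $R_k(n)$ be the smallest $N$ for which every red-blue coloring of the $k$-subsets of an $N$-set has a monochromatic subset of size $n$. Erd\H os, Hajnal, and Rado conjectured in 1965 that $R_3(n)$ is double exponential in $n$, which would make $R_k(n)$ a tower of height $k$.

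We disprove this conjecture by showing that $R_3(n)\le 2^{n^{O(\log^2 n)}}$. Consequently, $R_k(n)$ lies between two towers of height $k-1$, one with a quadratic and one with a quasi-polynomial on top. A saving of one exponential was known for semi-algebraic colorings and for colorings of bounded VC-dimension. Up to the quasi-polynomial, it holds for all two-colorings. In the off-diagonal case we obtain $R_3(s,n)\le 2^{n^{O(\log^2 s)}}$.
\end{abstract}

\section{Introduction}

{\bf Background and motivation.}
Write $R_k(s,n)$ for the smallest $N$ such that, however the $k$-subsets of an $N$-set are colored red and blue, there are $s$ elements spanning only red $k$-subsets or $n$ elements spanning only blue ones. Put $R_k(n)=R_k(n,n)$. Work of Erd\H os and Rado \cite{ER} and of Erd\H os, Hajnal, and Rado \cite{EHR} gives
$$2^{cn^2}\le R_3(n)\le 2^{2^{c'n}}.$$
The conjecture made in \cite{EHR}, later backed by a \$500 prize of Erd\H os, is that the upper bound is the truth apart from the value of $c'$. Subsequent improvements of the upper bound, such as that of Conlon, Fox, and Sudakov \cite{CFS}, affected only this constant.

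Triples govern all higher uniformities. Let $\twr_1(x)=x$ and $\twr_{i+1}(x)=2^{\twr_i(x)}$. The Erd\H os--Hajnal stepping-up lemma (see \cite{GRS}) and the Erd\H os--Rado inequality
\begin{equation}\label{eq:ER}
R_k(s,n)\le 2^{\binom{R_{k-1}(s-1,n-1)}{k-1}}+k-2
\end{equation}
place $R_k(n)$ between $\twr_{k-1}(cn^2)$ and $\twr_k(c'n)$. The main evidence for the larger value has been the theorem of Erd\H os and Hajnal that it is correct when four colors are allowed.

The smaller height is known to be correct for colorings with extra structure. Conlon, Fox, Pach, Sudakov, and Suk \cite{CFPSS} proved the bound $\twr_{k-1}(n^{O(1)})$ for semi-algebraic relations of bounded complexity. Following work of Fox, Pach, and Suk \cite{FPS}, this was extended to hypergraphs of bounded VC-dimension by Nguyen, Scott, and Seymour \cite{NSS}. These proofs reduce the problem to a graph and then use the structure of that graph.

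\medskip\noindent
{\bf Ramsey numbers for arbitrary relations.}
Our main result is that, with two colors, almost a full exponential can be saved without any assumption on the coloring.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for $n\ge3$,
$$R_3(n)\le 2^{n^{C\log^2 n}}.$$
\end{theorem}

\noindent Thus $\log\log R_3(n)=O(\log^3 n)$, and the conjecture of Erd\H os, Hajnal, and Rado is false. In particular, cliques behave very differently with two colors and with four. A difference of this kind was found for certain sparse hypergraphs by Conlon, Fox, and R\"odl \cite{CFR}. Combining Theorem \ref{thm:main} with \eqref{eq:ER} and the classical lower bound gives the following.

\begin{theorem}\label{thm:k}
For $k\ge 3$ and $n$ sufficiently large,
$$\twr_{k-1}(c_kn^2)\le R_k(n)\le \twr_{k-1}\big(n^{C_k\log^2 n}\big),$$
where $c_k,C_k>0$ depend only on $k$.
\end{theorem}

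\medskip\noindent
{\bf Off-diagonal Ramsey numbers.}
For fixed $s\ge 4$, the bound of \cite{CFS} is $R_3(s,n)\le 2^{c_sn^{s-2}\log n}$. We reduce the exponent of $n$ from linear to polylogarithmic in $s$. Theorem \ref{thm:main} is the case $s=n$.

\begin{theorem}\label{thm:off}
There is an absolute constant $C$ such that, for $3\le s\le n$,
$$R_3(s,n)\le 2^{n^{C\log^2 s}}.$$
\end{theorem}

\medskip\noindent
{\bf Methods.}
The proof is self-contained, but it borrows several ideas. Kelley and Meka \cite{KM} discovered that a one-sided pseudorandomness condition, spreadness, suffices for counting in very sparse sets. This was carried over to graphs by Kelley, Lovett, and Meka \cite{KLM} and by Filmus, Hatami, Hosseini, and Kelman \cite{FHHK}, and our Lemma \ref{lem:star} is a variant of their results. We replace their positivity argument by a reflection inequality, which also works for triple systems lying on a much sparser graph. Upper bounds relative to a sparse host go back to the relative sifting of Jaber, Liu, Lovett, Ostuni, and Sawhney \cite{JLLOS}, and greedy decompositions into spread pieces to Abboud, Fischer, Kelley, Lovett, and Meka \cite{AFKLM}. Controlling pairs more accurately than triples is familiar from hypergraph regularity \cite{Gow}. The envelopes in Lemma \ref{lem:game} come from the theory of games with incomplete information \cite{AM}.

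\medskip\noindent
{\bf Organization.}
Section \ref{sec:upper} deduces Theorem \ref{thm:off} from a recursive statement, Theorem \ref{thm:half}. Section \ref{sec:count} contains the counting lemmas. In Section \ref{sec:pot} we define a potential on random blue cliques, and in Section \ref{sec:struct} we describe its near-maximizers. Theorem \ref{thm:half} is proved in Section \ref{sec:proof}. A few remarks close the paper. Logarithms are natural unless a base is shown.

\section{Upper bounds}\label{sec:upper}

We begin with the idea. In the Erd\H os--Rado argument, each new vertex of a clique splits the usable pairs into two graphs, so $n$ vertices cost about $2^n$ graphs. We will instead \emph{double} a red clique at the cost of a factor $n$.

Imagine large sets $Y_1,\dots,Y_b,X$ all of whose transversals are blue cliques, and suppose that there is no larger blue clique. Then for every pair $x,x'\in X$ there is an $i$ such that $xx'y$ is red for all $y\in Y_i$. This covers the pairs in $X$ by $b<n$ graphs. Suppose also that each $Y_i$ contains a red $a$-set whose pairs form red triples with all of $X$. A red $a$-set in the $i$th graph would then complete a red $2a$-set. So a problem about red $2a$-sets has become $n$ problems about red $a$-sets.

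Such sets need not exist, and we replace them by a probability distribution on blue cliques. The counting lemmas let us enlarge the clique at an additive cost in entropy. A two-player game supplies a substitute for the red $a$-sets in the $Y_i$.

Fix $3\le s\le n$. We may assume that $n$ exceeds a suitable absolute constant. Put
$$j_0=\lceil\log_2 s\rceil,\qquad Q=n^{j_0+3},$$
and fix a coloring of the triples of a finite set $V$ with no blue $n$-set. A triple with a repeated vertex has no color. A graph on $V$ is a symmetric set of ordered pairs of distinct vertices. A \emph{red $a$-clique of $G$} is an $a$-tuple whose pairs are in $G$ and whose triples are red. Given a probability measure $\mu$ on $V$, we call $G$
\begin{itemize}
\item \emph{$(a,U)$-poor} if its red $a$-cliques have $\mu^a$-measure at most $\ee^{-U}$;
\item \emph{$U$-thin} if $\lambda^2(G)\le 1/Q$ for every probability measure $\lambda\le \ee^U\mu$.
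\end{itemize}

\begin{theorem}\label{thm:half}
There is an absolute constant $C_0$ such that the following holds with $\Lambda=Q^{C_0}$. Let $2\le a\le n$, $h\le n^{j_0}$, and $U\ge Q$. Suppose that the complete graph on $V$ is a union of $h$ graphs, each $(2a,\Lambda U)$-poor or $\Lambda U$-thin for $\mu$. Then there is a probability measure $\mu'\le \ee^{\Lambda U}\mu$ such that the complete graph is a union of at most $hn$ graphs, each $(a,U)$-poor or $U$-thin for $\mu'$.
\end{theorem}

\noindent\emph{Proof of Theorem \ref{thm:off}.}
Suppose that there is no red $s$-set either, and set $U_j=\Lambda^{j-1}Q$. The complete graph is $(2^{j_0},U_{j_0})$-poor for the uniform measure. Apply Theorem \ref{thm:half} with $(a,U)=(2^j,U_j)$ for $j=j_0-1,\dots,1$. We obtain a measure $\mu\le \ee^{2U_{j_0}}/|V|$ and a cover of the complete graph by at most $n^{j_0}$ graphs, each of $\mu^2$-measure at most $1/Q$. Hence $\sum_v\mu(v)^2\ge1/2$, and so $|V|\le 2\ee^{2U_{j_0}}$. Since $U_{j_0}=n^{O(j_0^2)}$, the theorem follows. $\hfill\square$

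\medskip
The rest of the paper proves Theorem \ref{thm:half}. We use the parameters
\begin{gather*}
b_1=Q^{-100},\qquad b_0=Q^{-200},\qquad \Delta=3Q^{205},\\
\delta=Q^{-C_1},\qquad R=\delta^{-4},\qquad c=\delta^{10},\qquad c_0=cQ^{-100},\qquad M=5Q/c_0,\\
\eps=c^{C_2},\qquad r=U\eps^{-3},\qquad \alpha=\eps^2/r,\qquad \beta=\alpha/Q^2,\qquad \Lambda=\eps^{-6}.
\end{gather*}
Here $\delta$ is the accuracy for triples and $\eps$ the accuracy for pairs. A quantity is \emph{small} if its absolute value is at most $Q^{O(1)}\delta^{\Omega(1)}$, and \emph{negligible} if it is at most $c^{-O(1)}\eps^{\Omega(1)}$. The implied constants are absolute and do not depend on $C_1,C_2$. We choose the constant $C_1$ so large that every small quantity below is less than $Q^{-300}$, and then $C_2$ so large that every negligible quantity is less than $c$. As $n$ is large, $\log(1/\eps)\le Q/2$.

\section{Counting lemmas}\label{sec:count}

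In this section, variables are independent and have finite range. A \emph{kernel} is a non-negative function of some of them. For a product $\Phi$ of kernels, $\|\Phi\|$ denotes the product of their maxima. All our lower bounds on counts come from the next lemma. Put
$$K(x,y)=\tfrac18(3+3x+3y-xy).$$

\begin{lemma}[Reflection]\label{lem:refl}
Let $\Phi_0$ be a kernel in $Z$, let $\Phi_1,f_1,\dots,f_m$ be kernels in $(Y,Z)$, and let $\Phi_2,g_1,\dots,g_m$ be kernels in $(X,Z)$. Suppose that, for every $I\subset[m]$,
$$\E_Z\Big[\Phi_0\Big(\E_Y\,\Phi_1\prod_{i\in I}f_i\Big)^2\Big]\le B\qquad\text{and}\qquad \E_Z\Big[\Phi_0\Big(\E_X\,\Phi_2\prod_{i\in I}g_i\Big)^2\Big]\le B.$$
Then $\E\big[\Phi_0\Phi_1\Phi_2\prod_{i\le m} K(f_i,g_i)\big]\le B$.
\end{lemma}

\begin{proof}
Let $\varphi(x)=\frac12(\sqrt3,x)$, and let $O=\frac12\left(\begin{smallmatrix}1&\sqrt3\\ \sqrt3&-1\end{smallmatrix}\right)$, an orthogonal matrix. Then
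$$\langle\varphi(x),O\varphi(y)\rangle=K(x,y),\qquad \langle\varphi(x),\varphi(y)\rangle=\tfrac34+\tfrac14xy.$$
Put $\mathbf f=\E_Y\,\Phi_1\bigotimes_i\varphi(f_i)$ and $\mathbf g=\E_X\,\Phi_2\bigotimes_i\varphi(g_i)$. The quantity to be bounded is $\E_Z[\Phi_0\langle\mathbf f,O^{\otimes m}\mathbf g\rangle]$. By the second identity, $\E_Z[\Phi_0|\mathbf f|^2]$ and $\E_Z[\Phi_0|\mathbf g|^2]$ are convex combinations of the expressions in the hypothesis. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Graphs}

A kernel $A(u,v)$ is \emph{$\eta$-spread} if, for all $[0,1]$-valued $f$ and $g$,
\begin{equation}\label{eq:spread}
\E[A(u,v)f(u)g(v)]\le(1+\eta)\,\E f\,\E g+\ee^{-r}.
\end{equation}
If no factor of $\Phi$ involves both $u$ and $v$, then fixing the other variables gives
\begin{equation}\label{eq:rem2}
\E[A\Phi]\le(1+\eta)\,\E\Phi+\ee^{-r}\|\Phi\|.
\end{equation}
We call this \emph{removing the edge} $uv$.

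\begin{lemma}\label{lem:star}
Let $\eta\ge\eps$ be negligible, let $\ell\le Q$, and let $B_j(w,u_j)\le \ee^{QM}$ be $\eta$-spread for $1\le j\le\ell$. Let $F\le \ee^{U/(2\eps)}$ be a kernel not involving $w$, with $\E F\le2$. For $I\subset[\ell]$, put $B_I=\prod_{j\in I}B_j$ and $\df(I)=\E[F(1-\E_wB_I)]$. Then, up to a negligible error,
$$\df([\ell])\le 6\ell^3\max_j\df(\{j\})^+.$$
\end{lemma}

\begin{proof}
Split $I$ into nearly equal parts $I_1,I_2$ and let $N=\E_wK(B_{I_1},B_{I_2})$. Take an even integer $m$ between $U/\eps^2$ and $2U/\eps^2$, and expand $\E N^m$ using $m$ copies of $w$. Apply Lemma \ref{lem:refl} with these copies as $Z$, with $Y=(u_j)_{j\in I_1}$, and with $X=(u_j)_{j\in I_2}$. Each expression in its hypothesis is the mean of a product of at most $2\ell m$ spread kernels on distinct pairs of variables. Since $2\ell mQM\le r/2$, removing them one by one gives $\E N^m\le(1+2\eta)^{2\ell m}$.

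Hence $N\le \ee^\eta(1+2\eta)^{2\ell}$ outside an event of probability at most $\ee^{-\eta m}\le \ee^{-U/\eps}$, and this event contributes negligibly to $\E[FN]$. As
$$8\,\E[F(N-1)]=\df(I)-3\df(I_1)-3\df(I_2),$$
we get $\df(I)\le3\df(I_1)+3\df(I_2)$ up to a negligible error. Iterate $\lceil\log_2\ell\rceil$ times.
\end{proof}

\subsection{Triple systems}

A \emph{complex} consists of a set of variables, a simple graph on them whose edges $e$ carry $\eps$-spread kernels $A_e\le \ee^M$, and a set of triangles $\tau$ of this graph, called its triples, which carry kernels $T_\tau\le \ee^\Delta$. Writing $\Pi_\tau=\prod_{e\subset\tau}A_e$, we require that
\begin{equation}\label{eq:spread3}
\E[T_\tau\Pi_\tau\, g f_1f_2f_3]\le(1+\delta)\,\E[\Pi_\tau\, g f_1f_2f_3]+\ee^{-R}\,\E f_1\,\E f_2\,\E f_3+\ee^{-r}
\end{equation}
whenever $f_1,f_2,f_3$ are $[0,1]$-valued functions of the three single variables of $\tau$, and $g$ is a product of $[0,1]$-valued functions of its three pairs. Note that $R$ is much smaller than $M$. It is essential for the application that we can count under so weak a hypothesis.

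Suppose that every factor of $\Phi_1$ involves at most one variable of $\tau$, and every factor of $\Phi_2$ at most two. Fixing the other variables, we can \emph{remove the triple} $\tau$:
\begin{equation}\label{eq:rem3}
\E[T_\tau\Pi_\tau\Phi_1\Phi_2]\le(1+\delta)\,\E[\Pi_\tau\Phi_1\Phi_2]+\ee^{-R}\|\Phi_2\|\,\E\Phi_1+\ee^{-r}\|\Phi_1\Phi_2\|.
\end{equation}
If there are at most $Q$ variables, and the maxima of the factors other than the $A_e$ have product at most $\ee^{3/\delta}$, then the additive errors in \eqref{eq:rem2} and \eqref{eq:rem3} are less than $\ee^{-R/2}$. For larger complexes we use the following.

\begin{lemma}\label{lem:upper}
Suppose that a complex has at most $m\le r/(2M)$ edges and triples, and that each pair lies in at most $R/(4\Delta)$ triples. Then the product of its kernels has mean at most $(1+2\delta)^m$.
\end{lemma}

\begin{proof}
We use induction on $m$. If there are no triples, remove an edge. Otherwise, apply \eqref{eq:rem3} to a triple $\tau$, with $\Phi_2$ the product of the other triple kernels that share a pair with $\tau$. Then $\|\Phi_2\|\le \ee^{3R/4}$, and both $\Pi_\tau\Phi_1\Phi_2$ and $\Phi_1$ come from smaller complexes. So the mean is at most $(1+\delta+\ee^{-R/4})(1+2\delta)^{m-1}+\ee^{-r/2}$.
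\end{proof}

\begin{lemma}\label{lem:ext}
Let $w$ be a variable of a complex with at most $Q$ variables, and let $\Pi'$ be the product of the edge kernels not involving $w$. Let $F=F'\Pi'$, where $F'\le \ee^{1/\delta}$ is a kernel not involving $w$ and $\E F\le2$. For a product $B$ of kernels of the complex at $w$, put $\df(B)=\E[F(1-\E_wB)]$. Suppose that $\df(A_{uw})^+$ is small for each edge $uw$, and that $\df(A_{uw}A_{vw}T_{uvw})^+$ is small for each triple $uvw$. Then $\df(B)^+$ is small when $B$ is the product of all kernels at $w$.
\end{lemma}

\begin{proof}
If $B$ is a product of edge kernels only, Lemma \ref{lem:star} applies. So let $B$ be the product of all edge kernels at $w$ and $t\ge1$ triple kernels at $w$. We partition the other variables into $X,Y,Z$ and factor $B=CC'B_0B_XB_Y$ as follows.

\medskip\noindent\emph{Case 1: $t\ge2$.}
Let $B_Y$ be the product over the triples meeting both $Y$ and $Z$, and define $B_X$ likewise. Let $B_0$ be the product over the edges and triples inside $Z\cup\{w\}$. Let $C$ be the product over the remaining edges and $C'$ that over the remaining triples. In a uniformly random partition, two given distinct triples fall into $B_Y$ and $B_X$ respectively with probability at least $3^{-4}$. Hence we may choose the partition so that each of $B_X,B_Y$ has at least $(t-1)/81\ge t/162$ factors.

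\medskip\noindent\emph{Case 2: $t=1$.}
Let $uvw$ be the triple, $Y=\{u\}$, and $Z=\{v\}$. Put $B_Y=A_{uw}T_{uvw}$, $B_0=A_{vw}$, and $C=C'=1$, and let $B_X$ be the product over the other edges.

\medskip
We claim that in both cases, up to a small error,
\begin{equation}\label{eq:merge}
\df(B)\le3\df(CC'B_0)+3\df(CC'B_0B_X)+3\df(CC'B_0B_Y).
\end{equation}
This suffices. After $O(\log Q)$ rounds of Case 1 at most one triple remains, and the errors have grown by a factor $9^{O(\log Q)}=Q^{O(1)}$. Case 2 then leads to products already dealt with.

Put $H=B_0K(B_Y,B_X)$. Then \eqref{eq:merge} says that $\E[FCC'H]\le\E F$ up to a small error. Write $\Pi'=\Pi''D$, where $D$ is the product over the edges meeting $Z$. Fix the values of $X$ and $Y$, weight the distribution of $Z$ by $D$, and weight that of $w$ by $C$. Norms and integrals below refer to these weighted measures. Let $p$ be an even integer between $\delta^{-2}$ and $2\delta^{-2}$, and let $p'$ be its conjugate exponent. In Case 1, H\"older's inequality, applied first in $Z$ and then in the resulting $p$ copies of $w$, gives
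$$\iint F'C'H\le\|F'\|_{p'}\|C'\|_{p'}N^{1/\kappa},\qquad N=\int\prod_{i,j\le p}H(Z_i,w_j)\ge0,\qquad \kappa=p^2.$$
In Case 2, the first application alone gives the same inequality with $N=\int\prod_{j\le p}H(Z,w_j)\ge0$ and $\kappa=p$. Since $F',C'\le \ee^{1/\delta}$ and $x^{1-1/p}\le x+1/p$,
$$\|F'\|_{p'}\|C'\|_{p'}\le \ee^{2\delta}\big(\|F'\|_1\|C'\|_1+\delta\big).$$
Moreover $\E\Pi''\le2$, and $\E\big[\Pi''\|F'\|_1\|C'\|_1\big]=\E[FCC']$. By removing the triples and then the edges at $w$, the latter is at most $\E F$ up to a small error.

It remains to bound $N$. Let $m=\lceil1/\eps\rceil$ and expand $\E_{X,Y}N^m$, where $X,Y$ have their unweighted distributions. No factor involves both $X$ and $Y$ except through $K$. So Lemma \ref{lem:refl} applies, with all copies of $Z$ and $w$ together playing the role of its variable $Z$. Each expression in its hypothesis is the mean of the product of the kernels of a complex, formed from two copies of $Y$ (or of $X$) and $m$ disjoint groups of copies of $Z$ and $w$. This complex has at most $Q^3\kappa m$ edges and triples. Each triple has at least two variables in one group, so each pair lies in at most $2Qp$ triples. Lemma \ref{lem:upper} therefore gives $\E N^m\le(1+2\delta)^{Q^3\kappa m}$.

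Thus $N^{1/\kappa}\le \ee^\delta(1+2\delta)^{Q^3}$ outside an event of probability at most $\ee^{-m}$. As $|FCC'H|\le \ee^{2Q^2M}$, this event contributes negligibly. This proves \eqref{eq:merge}.
\end{proof}

\section{A potential for blue cliques}\label{sec:pot}

From now on we assume the hypotheses of Theorem \ref{thm:half}. The \emph{poor graphs} are the $(2a,\Lambda U)$-poor members of the given cover. We may assume that there is at least one. All random vertices lie in the support of $\mu$.

We use standard facts on relative entropy $D(\cdot\|\cdot)$ and mutual information $I(\cdot\,;\cdot)$, for which see \cite{CT}. These include the chain rule, Pinsker's inequality, and
\begin{equation}\label{eq:gibbs}
D(\nu\|\rho)\ge\E_\nu\log g-\log\E_\rho\, g\qquad(g\ge0).
\end{equation}

\subsection{Certificates and a game}

Fix a poor graph $G$. A \emph{coupling} is the distribution $\pi$ of a random pair $(y,x)\in G$. We write $\pi^1,\pi^2$ for its marginals, $\bar\pi=\pi/(\pi^1\times\pi^2)$, $I(\pi)=I(y;x)$, and $\pi^\top$ for the distribution of $(x,y)$.

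A \emph{certificate} for $\pi$ consists of a kernel $A(y,x)\le \ee^M$ and a kernel $\omega(y_1,\dots,y_a)\le \ee^{2U}$ supported on red $a$-cliques of $G$ such that, for independent $y,y_1,\dots,y_a\sim\pi^1$ and $x\sim\pi^2$,
\begin{itemize}
\item[(C1)] $\E\omega\ge1$, and $\E[\omega\mid y_l]\le Q$ for every $l$;
\item[(C2)] $\E(\bar\pi-A)^+\le\sqrt\eps$;
\item[(C3)] $\sum_{l<l'}\E\big[\omega\, A(y_l,x)A(y_{l'},x)\one[y_ly_{l'}x\text{ is blue}]\big]\le Q^{-9}$.
\end{itemize}
In a \emph{weak certificate}, the four bounds are relaxed to $1/2$, $2Q$, $Q\sqrt\eps$, and $Q^{-8}$. Let $\cC$ be the set of couplings that have a certificate.

A \emph{splitting} of $\pi$ is a random coupling $\pi'$, taking finitely many values, with $\E\pi'=\pi$. Put
$$q(\pi)=cI(\pi)+\beta D(\pi^1\|\mu)+2\alpha D(\pi^2\|\mu),\qquad q^*(\pi)=q(\pi^\top).$$
The next lemma describes a game in which one player splits couplings so as to enter $\cC$, paying the increase in $q$, and the other splits them so as to leave $\cC$, paying the increase in $q^*$.

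\begin{lemma}\label{lem:game}
For each $0<\gamma<1$ there are bounded functions $W_0,W_1,W_2$ on couplings such that:
\begin{itemize}
\item[(a)] for $t=1,2$, we have $W_t\le1$, and $W_t+q^*$ is convex and at least $-1$;
\item[(b)] $W_0\ge W_1$, and every $\pi$ has a splitting with $\E(\one_\cC W_1^+-q)(\pi')\ge(W_0-q)(\pi)-2\gamma$;
\item[(c)] if $\pi^\top\in\cC$, then $\pi$ has a splitting with $\E(W_2^+-q)(\pi')\ge(W_2-q)(\pi)+\gamma/2$;
\item[(d)] $W_0(\pi)+W_2(\pi^\top)=1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\operatorname{cav}f(\pi)$ and $\operatorname{vex}f(\pi)$ be the supremum and infimum of $\E f(\pi')$ over splittings of $\pi$. These functions are concave and convex, respectively. Consider the equations
$$W_0=\operatorname{cav}\big(\one_\cC(W_1+\gamma)^+-q\big)+q,\qquad W_1=\operatorname{vex}\big(\min(1,W_0)+q^*\big)-q^*.$$
Their composition is a monotone map of the complete lattice of functions $-q^*\le W_1\le1$ to itself, so they have a solution by the Knaster--Tarski theorem. Define $W_2$ by (d). Since $0\le W_0\le2+q$ and $(W_2+q^*)(\pi)=1-(W_0-q)(\pi^\top)$, we get (a). Part (b) is immediate. If $\pi^\top\in\cC$, then $W_0(\pi^\top)\ge W_1(\pi^\top)+\gamma$, and hence
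$$W_2(\pi)+\gamma\le1-W_1(\pi^\top)=\operatorname{cav}(W_2^+-q)(\pi)+q(\pi).$$
This gives (c).
\end{proof}

\subsection{States}

Give each poor graph $n$ \emph{slots}, and number all slots $1,\dots,S$. Thus $n\le S\le Q/n^2$. There is one further slot, $0$, shared by all graphs. A \emph{state} $\sigma$ consists of the following data.
\begin{itemize}
\item Each slot $i\ge1$ is labeled \emph{idle}, \emph{type 1}, or \emph{type 2}. Slots of type 1 or 2 are \emph{active}, and $\cA$ is the set of active slots.
\item A distribution $\nu$ of a tuple of vertices $(v_0,\dots,v_S)$ is given. For every poor graph $G$, almost surely $v_iv_0\in G$ for all active slots $i$ of $G$, and all triples formed from $v_0$ and these $v_i$ are blue.
\item A \emph{reference} is given. This is a probability measure $\lambda_u$ on $V$ for each slot $u$, and a kernel $g_e(v_e)$ for each pair $e$ of slots, such that the probability measure $\rho\propto\prod_u\lambda_u\prod_eg_e$ is positive on the support of $\nu$.
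\end{itemize}
Since there is no blue $n$-set, each poor graph has at most $n-2$ active slots.

Subscripts on $\nu$ denote marginals. Let $\bar v=(v_1,\dots,v_S)$, let $\pi_i$ be the distribution of $(v_i,v_0)$, and let $\rho^e$ be the probability measure proportional to $g_e\prod_u\lambda_u$. Define
\begin{gather*}
d_u=D(\nu_u\|\mu),\qquad I_i=I(v_i;v_0),\qquad I_*=I(v_0;\bar v),\qquad \TC=D\Big(\nu\,\Big\|\prod_u\nu_u\Big),\\
D_e=D(\nu\|\rho^e),\qquad \Xi=D(\nu\|\rho),\qquad \Xi_*=\E_\nu\, D\big(\nu(\,\cdot\mid\bar v)\,\|\,\rho(\,\cdot\mid\bar v)\big).
\end{gather*}
By the chain rule, $\Xi_*\le D(\nu\|\rho')$ for every probability measure $\rho'$ obtained by multiplying $\rho$ by a function of $\bar v$.

For $i\in\cA$, let $W_{(i)}$ be the function $W_1$ or $W_2$ of the graph of slot $i$, according to its type. With $\bar S=\binom{S+1}2$ and $c_1=2c+\eps-\bar Sc_0$, the \emph{potential} of $\sigma$ is
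\begin{align*}
\Psi={}&\sum_{i\in\cA}\big(W_{(i)}(\pi_i)+cI_i-\beta d_i\big)-\alpha d_0+\eps\sum_{i=1}^SI_i\\
&-c_1I_*-c_0\Big(\TC+\sum_eD_e\Big)-b_0\Xi-b_1\Xi_*.
\end{align*}
Roughly speaking, $\Psi$ rewards active slots and charges for information carried by vertices, by pairs, and by larger sets of slots, at increasing prices. Information involving slot $0$ is much dearer than the rest. This will make it cheap to copy $v_0$ into an idle slot.

Let $\Psi^*$ be the supremum of $\Psi$ over all states. Taking all slots idle and $\nu=\rho=\mu^{S+1}$ shows that $\Psi^*\ge0$.

\subsection{Observations}

An \emph{observation} on a pair $e=\{u,u'\}$ is a finite random variable $\zeta$ whose distribution given the tuple depends only on $v_e$. It leads to a random state $\sigma_\zeta$, with the same labels and with distribution $\nu(\,\cdot\mid\zeta)$. To define its reference, let $l_e,l_u,l_{u'}$ be the ratios of the new marginals on $e,u,u'$ to the old ones, taken to be $0$ off the old supports. Replace $\lambda_u,\lambda_{u'}$ by the normalizations of $l_u\lambda_u,l_{u'}\lambda_{u'}$, and replace $g_e$ by $g_el_e/(l_ul_{u'})$, where $0/0=0$. Put
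$$J_t=I(\zeta;v_t),\qquad \Gamma=I(v_u;v_{u'}\mid\zeta)-I(v_u;v_{u'})=I(\zeta;v_e)-J_u-J_{u'}.$$
If $e=\{0,j\}$, the \emph{leak} of the observation is $\sum_{i\ne0,j}\big(I(\zeta;v_i\mid v_0)+J_i\big)$.

\begin{lemma}\label{lem:obs}
\emph{(a)} We have $\E\Psi(\sigma_\zeta)\ge\Psi(\sigma)-\kappa\Gamma-Q\alpha I(\zeta;v_e)$, where $\kappa=2c$ if $0\in e$ and $\kappa=\bar Sc_0$ otherwise.

\emph{(b)} Let $e=\{0,j\}$ with $j$ active, and let $\Psi^j$ be $\Psi$ without the summand of $j$ in the first sum. Then $\E\Psi^j(\sigma_\zeta)\ge\Psi^j(\sigma)-2c\Gamma-2\alpha J_0+\eps\cdot\mathrm{leak}$.
\end{lemma}

\begin{proof}
We list the expected changes.
\begin{itemize}
\item Each $d_t$ increases by $J_t$. So, by Lemma \ref{lem:game}(a), $W_{(i)}(\pi_i)+cI_i$ decreases by at most $2\alpha J_i+\beta J_0$.
\item $\TC$ increases by $\Gamma-\sum_{t\notin e}J_t$.
\item $I_i$ increases by $I(\zeta;v_i\mid v_0)-J_i$. This is at least $-J_0$, and it equals $\Gamma$ if $e=\{0,i\}$.
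\item $I_*$ increases by at most $\Gamma$ if $0\in e$, and decreases by $J_0$ otherwise.
\item $\Xi$, $\Xi_*$, and $D_e$ do not increase, by the chain rule, because $\rho$ and $\rho^e$ are multiplied by the same likelihood as $\nu$.
\item For $e'\ne e$, the vertices $v_u,v_{u'}$ are independent under $\rho^{e'}$. Hence $D_{e'}$ increases by $\Gamma+\E_\zeta\log\E_{\rho^{e'}}l_u+\E_\zeta\log\E_{\rho^{e'}}l_{u'}$, which is at most $\Gamma$ by Jensen's inequality.
\end{itemize}
Add these up, using $c_1+\bar Sc_0-\eps=2c$ and $S\beta\le\alpha$. The remaining losses in $\eps\sum I_i$ are covered by the gain $c_1J_0$ if $0\notin e$, and by the gains $c_0J_t$ if $0\in e$. In (b), the latter also cover the losses $(2\alpha+\beta)J_t$, since $c_0\ge2\eps+3\alpha$.
\end{proof}

Put
$$\Pen=cI_*+c_0\Big(\TC+\sum_eD_e\Big)+\alpha d_0+\beta\sum_{i\in\cA}d_i.$$

\begin{lemma}\label{lem:pen}
Every state satisfies $\Psi+\Pen/2\le Q$.
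\end{lemma}

\begin{proof}
As $V$ is finite, $\Psi'=\Psi+\Pen/2$ is bounded above. Take a state within $1$ of its supremum. For $0\in e$, the proof of Lemma \ref{lem:obs}(a) applies to $\Psi'$ with some $\kappa\ge c$. Let $\zeta$ be a fresh sample of $(v_1,\dots,v_{i-1})$ given $(v_0,v_i)$. Then $\Gamma=I(v_0;v_i\mid v_1,\dots,v_{i-1})-I_i$ and $I(\zeta;v_0,v_i)\le\TC$, so $-c\Gamma\le1+Q\alpha\TC$. Summing over $i$ gives
$$c\sum_iI_i\le cI_*+S+SQ\alpha\TC.$$
Also $\sum_iI_i\le\TC$. Therefore
$$\Psi'\le S+(c+\eps)\sum_iI_i-(c_1-c/2)I_*-c_0\TC/2\le2S,$$
and the supremum is at most $2S+1\le Q$.
\end{proof}

Any splitting of $\pi_j$ is realized by an observation on $\{0,j\}$. To \emph{retire} an active slot $j$ is to observe $v_j$ and then declare $j$ idle. Here $\Gamma=-I_j$ and $J_0=I_j$, so by Lemma \ref{lem:obs}(b) the expected change in $\Psi$ is at least $-W_{(j)}(\pi_j)+\eps\cdot\mathrm{leak}$. Consequently, if we split $\pi_j$ and then retire $j$ in some outcomes, the expected change in $\Psi$ is at least
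$$\E\big[W_{(j)}(\pi')\one[j\text{ is kept}]-q(\pi')\big]-(W_{(j)}-q)(\pi_j)+\eps\,\E[\text{total leak}].$$
Lemma \ref{lem:game} thus provides two moves. Their expected gains, apart from the leak term, are as follows.
\begin{itemize}
\item A \emph{type 1 move}, at a slot $j$ of type 1, uses the splitting in (b) and keeps $j$ only if $\pi'\in\cC$ and $W_1(\pi')\ge0$. It gains at least $W_0(\pi_j)-W_1(\pi_j)-2\gamma\ge-2\gamma$.
\item A \emph{type 2 move}, at a slot $j$ of type 2 with $\pi_j^\top\in\cC$, uses the splitting in (c) and keeps $j$ only if $W_2(\pi')\ge0$. It gains at least $\gamma/2$.
\end{itemize}

\begin{lemma}\label{lem:safe}
If $\gamma$ is sufficiently close to $0$, there is a state with $\Psi\ge\Psi^*-\eps^5$ in which $\pi_i$ has a weak certificate for every slot $i$ of type 1, and $\pi_i^\top\notin\cC$ for every slot $i$ of type 2.
\end{lemma}

\begin{proof}
Start from a state with $\Psi\ge\Psi^*-\gamma$. Make one move at each slot of type 1. Then make type 2 moves for as long as one is available, but at most $60S$ times. Since $\Psi\le\Psi^*$ throughout,
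$$\E[\Psi^*-\Psi(\text{final state})]+\tfrac\gamma2\,\E[\text{number of type 2 moves}]+\eps\,\E[\text{total leak}]\le3S\gamma.$$
So with probability at least $9/10$ no type 2 move is available at the end, and with probability tending to $1$ as $\gamma\to0$ the final potential is at least $\Psi^*-\eps^5$.

Consider a slot of type 1 that is kept. Let $\pi\in\cC$ be its coupling just after its move, and let $\tilde\pi$ be its final coupling. By the chain rule, the expected total leak bounds the expectations of $D(\tilde\pi^1\|\pi^1)$ and $D\big(\tilde\pi\,\|\,\tilde\pi^2(x)\pi(y\mid x)\big)$. So both tend to $0$ in probability. Keep the certificate of $\pi$, whose kernels are bounded independently of $\gamma$. By Pinsker's inequality, up to errors tending to $0$, the quantities in (C1) are unchanged, and those in (C2) and (C3) are averages over $x\sim\tilde\pi^2$ of fixed non-negative functions. Since $\E\tilde\pi^2=\pi^2$, each of the latter grows by a factor exceeding $Q/2$ with probability at most $2/Q$. A union bound over the slots completes the proof.
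\end{proof}

\section{The structure of a near-maximizer}\label{sec:struct}

Fix $\gamma\le\eps$ and a state $\sigma$ as in Lemma \ref{lem:safe}. In this section, $\E$ without a subscript and all densities refer to the product measure $\prod_u\nu_u$.

\subsection{Pairs}

For $i\in\cA$, convexity gives a function $\ell_i(v_i,v_0)$ such that
\begin{equation}\label{eq:subgrad}
(W_{(i)}+q^*)(\pi)\ge\E_\pi\ell_i
\end{equation}
for all couplings $\pi$ supported within the support of $\pi_i$, with equality at $\pi_i$.

For an event $B$ of $\nu$-probability $z>0$, let $\sigma_B$ be the state obtained by conditioning $\nu$ on $B$ and keeping the reference. Let $\operatorname{gap}(B)\ge0$ be the sum over $i\in\cA$ of the slack in \eqref{eq:subgrad} for the couplings of $\sigma_B$. Let $h(z)$ be the binary entropy. On averaging over $B$ and its complement, each of $d_u,I_*,\TC,D_e,\Xi,\Xi_*$ increases by at most $h(z)$, and each $I_i$ decreases by at most $h(z)$. As the complement has potential at most $\Psi^*$, we obtain
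\begin{equation}\label{eq:restrict}
z\big(\Psi^*-\Psi(\sigma_B)+\operatorname{gap}(B)\big)\le\eps^5+h(z).
\end{equation}
If $z\ge\eps$, then \eqref{eq:restrict} and Lemma \ref{lem:pen} give $\operatorname{gap}(B)\le Q$ and $\Pen(\sigma_B)\le4Q$.

For $e=\{u,u'\}$, consider the functions
$$\iota_e=\log\frac{\nu_e}{\nu_u\nu_{u'}},\qquad \phi_e=\log\frac{\nu_e}{(\rho^e)_e},\qquad \phi_u=\log\frac{\nu_u}{\lambda_u},\qquad \psi_u=\log\frac{\nu_u}{\mu}.$$
Each of the following bounds fails with $\nu$-probability at most $\eps$:
\begin{equation}\label{eq:tails}
\begin{gathered}
-Q\le\iota_e,\phi_e,\phi_u\le M,\qquad \iota_{\{0,i\}}\le5Q/c,\qquad \psi_u\ge-Q,\qquad \alpha\psi_0\le4Q,\\
\beta\psi_i\le4Q\ \text{ and }\ |\ell_i|\le9Q^3\quad(i\in\cA),\qquad \nu\le \ee^M\textstyle\prod_u\nu_u.
\end{gathered}
\end{equation}
Indeed, a log-likelihood ratio is below $-Q$ with probability at most $\ee^{-Q}$. For any other bound, let $B$ be the event that it fails, and suppose that $z\ge\eps$. The conditional means on $B$ of $\iota_e$, $\iota_{\{0,i\}}$, and $\log(\nu/\prod\nu_u)$ exceed the values of $\TC$, $I_*$, and $\TC$ in $\sigma_B$, respectively, by at most $S\log(1/z)$. Those of $\phi_e$, $\phi_u$, and $\psi_u$ are at most the values of $D_e$, of $D_{e'}$ for a pair $e'\not\ni u$, and of $d_u$. That of $\ell_i$ lies between $-1-\operatorname{gap}(B)$ and the value of $1+q^*$ at the $i$th coupling of $\sigma_B$. In each case this contradicts $\operatorname{gap}(B)\le Q$ or $\Pen(\sigma_B)\le4Q$.

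\begin{lemma}\label{lem:pairs}
For each pair $e$ there is a set of \emph{good} values of $v_e$, of probability $1-O(\eps)$, on which all bounds in \eqref{eq:tails} depending only on $v_e$ hold, such that $A_e=\ee^{\iota_e}\one[v_e\text{ is good}]$ satisfies \eqref{eq:spread} with $\eta=\eps$ and with $\ee^{-100r}$ in place of $\ee^{-r}$.
\end{lemma}

\begin{proof}
Let $|B|$ denote the measure of a rectangle $B$ under $\nu_u\times\nu_{u'}$. Choose rectangles $B_1,B_2,\dots$ for as long as possible, each with both sides of measure at least $\ee^{-100r}$, such that $P_j=B_j\setminus\bigcup_{l<j}B_l$ satisfies $\nu_e(P_j)>(1+\eps)|B_j|$. Let $z=\nu_e(\bigcup_jP_j)$ and $\xi=\eps/16$.

Define an observation as follows. If $v_e\in P_j$, then $\zeta=j$ with probability $\xi$. In all other cases $\zeta=0$. Now $\Gamma$ is the average over outcomes of
$$D(\nu_e^\zeta\|\nu_e)-D(\nu_u^\zeta\|\nu_u)-D(\nu_{u'}^\zeta\|\nu_{u'}),$$
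where the superscript denotes conditioning. For $\zeta=j\ge1$ this is at most $\log(|B_j|/\nu_e(P_j))\le-\eps/2$. For $\zeta=0$ it is at most $4\xi^2z$, since relative entropy is bounded by the $\chi^2$-divergence. Hence $\Gamma\le-\xi z\eps/4$. Similarly, $I(\zeta;v_e)\le201r\xi z$. As $\alpha r=\eps^2$, Lemma \ref{lem:obs}(a) gives $c_0\xi z\eps/8\le\eps^5$, so $z\le\eps$.

Call a value in the support of $\nu_e$ good if it lies outside $\bigcup_jP_j$ and satisfies the relevant bounds in \eqref{eq:tails}. The required inequality holds for indicator functions by the maximality of the sequence, and hence for all $[0,1]$-valued functions by bilinearity.
\end{proof}

All degrees of $A_e$, that is, its averages over one variable, are at most $1$. Put
$$\Pi=\prod_eA_e,\qquad \Pi_*=\prod_{i=1}^SA_{0i},\qquad Z(\bar v)=\E_{v_0}\Pi_*.$$
Adding one slot at a time, Lemma \ref{lem:star} and edge removal show that $\E\Pi-1$ is negligible. They also show that $\E[F|Z-1|]$ is negligible, where $F$ is the density of the $\bar v$-marginal of the part of $\nu$ on which the last bound in \eqref{eq:tails} holds. So, for a suitable negligible $\eta$, the following event $\mathcal G$ has probability at least $1-\eta$: all pairs are good, the last bound in \eqref{eq:tails} holds, and $|Z-1|\le\eta$.

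Let $\nu^1=\nu(\,\cdot\mid\mathcal G)$, let $f$ be its density, and let $\bar f=\E_{v_0}f$. The pair marginals satisfy $f_e\le A_e/(1-\eta)$. Suppose that $0\le g\le1$ depends on a set $\tau$ of at most three slots. Removing edges gives, for a negligible $\eta'$,
\begin{equation}\label{eq:marg}
\E[\Pi g]\le(1+\eta')\,\E[\Pi_\tau g]+\ee^{-50r},\quad\text{and the same bound for }\E[\bar f\Pi_*g]\text{ if }0\in\tau.
\end{equation}
The densities $f$, $\Pi$, and $\bar f\Pi_*$ all have total mass $1$ up to negligible errors. It follows that their marginals on every pair agree up to a negligible error in $L^1$.

Define $y_0=\log(f/\Pi)$, $y_1=\log(f/(\bar f\Pi_*))$, $\kappa_e=\bar Sc_0+c_1\one[0\in e]$, and
$$L_1=\sum_{i\in\cA}\big(\ell_i-(2\alpha+\beta)\psi_i-\beta\psi_0\big)-\alpha\psi_0,\qquad L_2=L_1-\sum_e\kappa_e\log A_e.$$
When all pairs are good, the absolute values of the terms of $L_2$ sum to at most $Q^5$, by \eqref{eq:tails}. The next two lemmas linearize $\Psi$ from above and from below.

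\begin{lemma}\label{lem:lin}
We have $\E_{\nu^1}[L_2-b_0y_0-b_1y_1]\ge\Psi^*-4c$.
\end{lemma}

\begin{proof}
By \eqref{eq:restrict}, both $\Psi^*-\Psi(\sigma_{\mathcal G})$ and $\operatorname{gap}(\mathcal G)$ are negligible. We bound $\Psi(\sigma_{\mathcal G})$ from above. The first line of its definition is at most $\E_{\nu^1}L_1$ up to a negligible error, since $d_u\ge\E_{\nu^1}\psi_u$ and $\eps\sum I_i\le\eps\TC\le4Q\eps/c_0$. Also $D_e\ge D\big(\nu^1\|\nu^1_e\prod_{u\notin e}\nu^1_u\big)$. So \eqref{eq:gibbs} and edge removal give
$$\TC\ge\E_{\nu^1}\log\Pi-1,\qquad I_*\ge\E_{\nu^1}\log\Pi_*-1,\qquad D_e\ge\E_{\nu^1}\log(\Pi/A_e)-1.$$
These terms therefore cost at least $\sum_e\kappa_e\E_{\nu^1}\log A_e-3c$.

Wherever $\Pi>0$, the density of $\rho$ is a constant multiple of $\Pi\ee^\phi$, with $\phi=(S-1)\sum_u\phi_u-\sum_e\phi_e$. Hence
$$\Xi\ge\E_{\nu^1}[y_0-\phi]+\log\E[\Pi\ee^\phi],\qquad \Xi_*\ge\E_{\nu^1}\big[y_1-\phi+\log\E_{v_0}[\Pi_*\ee^\phi]\big].$$
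By Jensen's inequality, the last terms are, up to negligible errors, at least the means of $\phi$ under $\Pi$ and under $\bar f\Pi_*$. Now $\phi$ is a sum of functions of pairs, each bounded by $QM$. So both means equal $\E_{\nu^1}\phi$ up to negligible errors. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:low}
Let $\sigma'$ be a state with the same labels as $\sigma$, with reference $(\lambda'_u,g'_e)$, and with distribution $\nu'=F\prod\lambda'_u\prod g'_e$. Suppose that every subproduct of the $g'_e$ has mean at most $2$ under $\prod\lambda'_u$, that $(v_i,v_0)$ is almost surely good for $i\in\cA$, and that $\nu'_u\le \ee^{20r}\nu_u$ for $u\in\cA\cup\{0\}$. Then
$$\Psi(\sigma')\ge\E_{\nu'}\Big[L_1-\sum_e\kappa_e\log g'_e-3c\log^+F\Big]-b_0\Xi(\sigma')-b_1\Xi_*(\sigma')-4c.$$
\end{lemma}

\begin{proof}
For $u\in\cA\cup\{0\}$ we have $d_u\le\E_{\nu'}\psi_u+20r$. By \eqref{eq:subgrad}, the first line of $\Psi(\sigma')$ is thus at least $\E_{\nu'}L_1$ up to a negligible error. Next, $\TC\le D(\nu'\|\prod\lambda'_u)$, and $I_*$ is at most the relative entropy of $\nu'$ with respect to the normalization of $\prod\lambda'_u\prod_{e\not\ni0}g'_e$. So each of $\TC$, $I_*$, and $D_e$ is at most $1+\E_{\nu'}\big[\log^+F+\sum_{e'}\log g'_{e'}\big]$, where the sum is over all pairs, the pairs containing $0$, and the pairs other than $e$, respectively. The prices of these terms sum to less than $3c$.
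\end{proof}

\subsection{Triples}

Put $b_\tau=b_0+b_1\one[0\in\tau]$.

\begin{lemma}\label{lem:triples}
For each triple $\tau$ of slots there is a kernel $T_\tau\le \ee^\Delta$ such that:
\begin{itemize}
\item[(a)] $\Pi_\tau T_\tau\le f_\tau$ and $\E[\Pi_\tau T_\tau]\ge1-\delta$;
\item[(b)] \eqref{eq:spread3} holds with $\ee^{-2r}$ in place of $\ee^{-r}$;
\item[(c)] $-Q\le\log T_\tau\le6Q^5/b_\tau$ wherever $T_\tau>0$.
\end{itemize}
Moreover, put
$$L=L_1-\sum_{e\subset\cA\cup\{0\}}\kappa_e\log A_e-\sum_{\tau\subset\cA\cup\{0\}}b_\tau\log T_\tau.$$
There is a distribution $\nu^2$, at small $L^1$ distance from $\nu^1$, on whose support all the kernels are positive, with $\E_{\nu^2}L\ge\Psi^*-Q^{-95}$. Where the kernels are positive, the absolute values of the terms of $L$ sum to at most $Q^9$.
\end{lemma}

\begin{proof}
For $t=0,1$ we have $\E_{\nu^1}\ee^{-y_t}\le2$, and so $\E_{\nu^1}y_t^-\le1$. Lemma \ref{lem:lin} then gives $\E_{\nu^1}y_0^+\le Q^{206}$. Hence
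$$Y=L_2-b_0y_0-b_1y_1-3cy_0^+$$
satisfies $\E_{\nu^1}Y\ge\Psi^*-\delta^7$. We first show that, for every event $P$ and all $\delta^2\le\xi\le1/2$,
\begin{equation}\label{eq:badsets}
\E_{\nu^1}[Y\mid P]\le\Psi^*-5\xi\quad\Longrightarrow\quad\nu^1(P)\le\delta^2.
\end{equation}
Let $z=\nu^1(P)$ and $\nu'\propto(1-\xi\one_P)\nu^1$, so that $D(\nu'\|\nu^1)\le4\xi^2z$. Use the reference $(\nu_u,A_e)$, and bound $\Xi_*$ by comparison with $\bar f\Pi_*$. Lemma \ref{lem:low} gives $\E_{\nu'}Y\le\Psi^*+4\xi^2z+9c$. Since $\nu^1=\xi z\,\nu^1(\,\cdot\mid P)+(1-\xi z)\nu'$, we get $\xi^2z\le2\delta^7$. This proves \eqref{eq:badsets}.

Apply \eqref{eq:badsets} with $P=\{Y<-3\}$ and $\xi=1/2$. It follows that the event
$$\mathcal G'=\{-Q\le y_0\le2Q^5/b_0,\ \ -Q\le y_1\le2Q^5/b_1\}$$
has $\nu^1$-probability at least $1-2\delta^2$. On $\mathcal G'$, the density $f$ is bounded by $\ee^{2Q^5/b_0}\Pi$ and by $\ee^{2Q^5/b_1}\bar f\Pi_*$. Let $T^0_\tau=f_\tau/\Pi_\tau$. By \eqref{eq:marg} and Markov's inequality, except with $\nu^1$-probability $3\delta^2$,
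\begin{equation}\label{eq:Tbounds}
-Q\le\log T^0_\tau\le3Q^5/b_0,\qquad\text{and}\qquad \log T^0_\tau\le3Q^5/b_1\ \text{ if }0\in\tau.
\end{equation}

A \emph{patch} $C$ on $\tau$ is given by a box $B_1\times B_2\times B_3$, with all sides of measure at least $\ee^{-3r}$, and a set $E_e$ of values of $v_e$ for each pair $e\subset\tau$. It consists of the triples in the box whose pairs lie in the sets $E_e$. Let $\operatorname{vol}(C)$ be the product measure of the box. Choose patches $C_1,C_2,\dots$ for as long as possible so that $P_j=C_j\setminus\bigcup_{l<j}C_l$ satisfies
$$z_j:=\nu^1(P_j)>(1+\delta)\,\E[\Pi_\tau\one_{C_j}]+\ee^{-R}\operatorname{vol}(C_j).$$
In particular, $z_j\ge \ee^{-10r}$.

Consider the distribution $\nu'=\nu^1(\,\cdot\mid P_j)$. As its reference take $(\nu_u,A_e)$, with the three measures on $\tau$ conditioned on the sides of the box and the three kernels restricted to the sets $E_e$. In Lemma \ref{lem:low} we then have $F\le \ee^{y_0+R}$. By \eqref{eq:marg},
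$$\Xi=\E_{\nu'}y_0+\log\big(\E[\Pi\one_{C_j}]/z_j\big)\le\E_{\nu'}y_0-\delta/3.$$
If $0\in\tau$, comparison with $\bar f\Pi_*\one_{C_j}$ gives $\Xi_*\le\E_{\nu'}y_1$ in the same way. If $0\notin\tau$, comparison with $\bar f\Pi_*\one_{P_j}$ gives $\Xi_*\le\E_{\nu'}y_1+\eta$. As $cR=\delta^6$, Lemma \ref{lem:low} yields $\E_{\nu'}Y\le\Psi^*-b_0\delta/4$. Now \eqref{eq:badsets} with $\xi=\delta^2$ shows that $\nu^1(\bigcup_jP_j)\le\delta^2$.

Let $T_\tau$ equal $T_\tau^0$ on the triples outside $\bigcup_jP_j$ that satisfy \eqref{eq:Tbounds}, and let it be $0$ elsewhere. Then (a) and (c) hold. Part (b) holds for indicator functions by the maximality of the sequence, and in general by multilinearity.

Let $\nu^2$ be $\nu^1$ conditioned on $\mathcal G'$ and on all $T_\tau$ being positive. The discarded probability is small and $Y\le Q^5+b_0y_0^-+b_1y_1^-$, so $\E_{\nu^2}Y\ge\Psi^*-3b_1$. Put $Z'(\bar v)=\E_{v_0}\big[\Pi_*\prod_{\tau\ni0}T_\tau\big]$. The density of $\nu^2$ is at most $2f$ and at most $2\ee^\Delta\Pi$. Removing triples and edges, with a new copy of $v_0$ for the last bound, gives
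$$\E_{\nu^2}\Big[\ee^{-y_0}\prod_\tau T_\tau\Big]\le4,\qquad \E_{\nu^2}\Big[\frac{\ee^{-y_1}}{Z'}\prod_{\tau\ni0}T_\tau\Big]\le2,\qquad \E_{\nu^2}Z'\le2.$$
By Jensen's inequality, $\E_{\nu^2}\big[L_2-\sum_\tau b_\tau\log T_\tau\big]\ge\Psi^*-7b_1$. Finally, the terms involving idle slots sum to at most $Q^{-96}$, because $\log A_e,\log T_\tau\ge-Q$. Omitting them gives the bound on $\E_{\nu^2}L$.
\end{proof}

\section{Proof of Theorem \ref{thm:half}}\label{sec:proof}

We keep the notation of Section \ref{sec:struct}. For $i\in\cA$, let
$$p_i(x,x')=\E_{v_i}\big[A_{0i}(x,v_i)A_{0i}(x',v_i)\one[xx'v_i\text{ is blue}]\big].$$
If $i$ is a slot of $G$, let $G_i$ be the set of pairs in $G$ with $p_i\le Q^{-10}$. Let $G_0$ be the set of pairs of $G$ lying in no $G_i$ with $i$ an active slot of $G$. We will show that, on most of the vertex set, the graphs $G_i$ are poor and $G_0$ is thin.

\subsection{Doubling a red clique}

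\begin{lemma}\label{lem:red}
For each $i\in\cA$ there is a set $V_{(i)}$ with $\nu_0(V_{(i)})\le a/Q$ such that the red $a$-cliques of $G_i$ avoiding $V_{(i)}$ have $\nu_0^a$-measure at most $\ee^{-2U}$.
\end{lemma}

\begin{proof}
We first show that $\pi_i^\top\notin\cC$. For type 2 this is part of Lemma \ref{lem:safe}. For type 1, the coupling $\pi_i$ has a weak certificate. Suppose that $\pi_i^\top$ has a certificate too.

Let $A(y,x)$ be the minimum of $A_{0i}(x,y)$ and the pair kernels of the two certificates. It is as spread as $A_{0i}$, its degrees are at most $1$, and by (C2) its mean is $1$ up to a negligible error. Let $\omega(y_1,\dots,y_a)$ and $\omega'(x_1,\dots,x_a)$ be the clique kernels of the certificates, rescaled to have mean $1$. Their one-variable marginals are at most $4Q$.

Put $B(\mathbf y,x)=\prod_lA(y_l,x)$. Lemma \ref{lem:star}, with $w=x$ and $F=\omega$, shows that $\E[\omega B]\ge1$ up to a negligible error. If $\mathbf y$ is regarded as a single variable with density $\omega$, then $B$ is $2a\eps$-spread, by edge removal. Hence $\E_x(1-\E_{\mathbf y}[\omega B])^+$ is negligible. Lemma \ref{lem:star}, now with $w=\mathbf y$ and $F=\omega'$, gives
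$$\E\Big[\omega\,\omega'\prod_{l,m\le a}A(y_l,x_m)\Big]\ge\frac12.$$
To bound the contribution of tuples in which $y_ly_{l'}x_m$ is blue, remove all edges except $y_lx_m$ and $y_{l'}x_m$. By (C3), these contributions sum to $O(aQ\cdot Q^{-8})$. The same holds for triples $y_lx_mx_{m'}$. All other tuples that contribute are red $2a$-cliques of $G$.

The integrand is at most $4\ee^{4U+a^2M}$, and $\nu_0,\nu_i\le \ee^{4Q/\beta}\mu$ on the vertices concerned. So the red $2a$-cliques of $G$ have $\mu^{2a}$-measure at least
$$\tfrac1{16}\exp(-4U-a^2M-8aQ/\beta)>\ee^{-\Lambda U}.$$
This contradicts the poorness of $G$. Thus $\pi_i^\top\notin\cC$.

Now consider kernels $\omega$ on independent variables with distribution $\nu_0$ that are supported on red $a$-cliques of $G_i$, satisfy $\omega\le \ee^{2U}\E\omega$, and have all one-variable marginals at most $Q$. Choose one with $\E\omega$ as large as possible. If $\E\omega\ge1$, then $A_{0i}$ and $\omega/\E\omega$ form a certificate for $\pi_i^\top$. Hence $\E\omega<1$, and the set $V_{(i)}$ on which some marginal equals $Q$ has measure at most $a/Q$. If the cliques avoiding $V_{(i)}$ had measure more than $\ee^{-2U}$, we could add a positive multiple of their indicator to $\omega$.
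\end{proof}

\subsection{Copying the shared vertex}

Let $V'$ be the set of $x$ such that $\E[A_{0i}\mid v_0=x]\ge1-\sqrt\eps$ for all $i\ge1$, and $\E[\Pi_\tau T_\tau\mid v_0=x]\ge1-\sqrt\delta$ for all $\tau\ni0$. By Markov's inequality, $1-\nu_0(V')$ is small. Call a probability measure $\lambda$ \emph{admissible} if it is supported on $V'$ and $\lambda\le2\ee^U\nu_0$.

Given an admissible $\lambda$, take independent variables $x,x'\sim\lambda$ and $v_i\sim\nu_i$ for $i\in\cA$. Expectations now refer to these variables. Take the kernels $A_e,T_\tau$ inside $\cA\cup\{0\}$, using those that involve slot $0$ once with $x$ and once with $x'$. By Lemmas \ref{lem:pairs} and \ref{lem:triples}, this is a complex. None of its kernels involves both $x$ and $x'$.

Put $\hat A_i=A_{0i}(x,v_i)A_{0i}(x',v_i)$ and $m_i(x,x')=\E_{v_i}\hat A_i$. A pair $(x,x')$ is \emph{balanced} if $|m_i-1|\le\delta$ for all $i\in\cA$. By Lemma \ref{lem:star} and edge removal, the unbalanced pairs have small measure.

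A \emph{tilt} of slot $i$ is a kernel $t_i(x,x',v_i)\le Q^{10}$ such that $\E_{v_i}[\hat A_it_i]=1$ for every balanced pair. The \emph{trivial} tilt is $1/m_i$. Given a tilt of each active slot and a set $B\subset\cA$, let $\Theta_B$ be the product of the kernels inside $B\cup\{x,x'\}$, the tilts $t_i$ with $i\in B$, and the indicator that $(x,x')$ is balanced.

The next lemma is what the counting lemmas are for. Tilting all slots at once may concentrate on an exponentially unlikely event, yet each marginal is affected only by its own tilts.

\begin{lemma}\label{lem:local}
For any tilts and any $B\subset\cA$, the quantity $\E\big|\E[\Theta_\cA\mid x,x',v_B]-\Theta_B\big|$ is small.
\end{lemma}

\begin{proof}
Let $i\in\cA\setminus B$, and write $\Theta_{B\cup\{i\}}=\Theta_BHt_i$. It suffices to prove that $\E\big[\Theta_B|\E_{v_i}[Ht_i]-1|\big]$ is small. Let $0\le g\le1$ not involve $v_i$, and let $0\le t(x,x',v_i)\le Q^{10}$. Removing the triples at $i$, and then the edges from $i$ to $B$, gives
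\begin{equation}\label{eq:uptilt}
\E[g\Theta_BHt]\le(1+\delta)^{Q^2}\E[g\Theta_B\hat A_it]+\delta.
\end{equation}
Repeated use of this with $t=t_i$ gives $\E\Theta_B\le2$.

We check the hypotheses of Lemma \ref{lem:ext} for $F=\Theta_B$ and $w=v_i$. Suppose that $0\le g\le1$ depends only on the ends of an edge $uv$. Eliminate the other slots of $B$ by \eqref{eq:uptilt}, bound the at most two remaining tilts by $Q^{10}$, and remove the remaining triples and the other edges. Up to a small error, this gives $\E[g\Theta_B]\le4Q^{20}\E[gA_{uv}]$.

For a triple $uvw$, the function $d=\E_w[A_{uw}A_{vw}T_{uvw}]$ is at most $1+\delta$ where $A_{uv}>0$, by Lemma \ref{lem:triples}(a). Also $\E A_{uv}\le1$ and $\E[A_{uv}d]\ge1-\sqrt\delta$, using the definition of $V'$ when $x$ or $x'$ is involved. Taking $g=(1-d)^+$ verifies the hypothesis for $uvw$. The hypothesis for an edge $uw$ follows in the same way, with $g$ a function of $u$ alone.

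Lemma \ref{lem:ext} now gives $\E[\Theta_BH]\ge\E\Theta_B$ up to a small error. Multiply by $Q^{10}$ and subtract \eqref{eq:uptilt} with $g=1$ and $t=Q^{10}-t_i$. We get $\E[\Theta_BHt_i]\ge\E\Theta_B$ up to a small error. Together with \eqref{eq:uptilt} for $t=t_i$ and $g=\one[\E_{v_i}[Ht_i]>1]$, this proves the claim.
\end{proof}

Below, $L$ is always evaluated with $v_0=x$.

\begin{lemma}\label{lem:copy}
Let $E$ be a set of pairs $(x,x')$ with $z=\E[\one_E\Theta_\cA]\ge \ee^{-2Q}$, and let $\nu'$ have density $\one_E\Theta_\cA/z$. Put $x$ in slot $0$, put $x'$ in any idle slot, and make the other idle slots constant. With a suitable reference, this is a state of potential at least $\E_{\nu'}L-Q^{-90}$. In particular, $\E_{\nu'}L\le\Psi^*+Q^{-90}$.
\end{lemma}

\begin{proof}
The kernels are supported within the supports of the marginals of $\nu$, so the conditions on active slots hold. As the reference, take the distributions of the variables and the edge kernels of the complex, with $g'_e=1$ on all other pairs.

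In Lemma \ref{lem:low}, $F$ is then at most $\ee^{Q^2}$ times the product of the triple kernels. So $\Xi$ is at most $Q^2+1$ plus the sum of $\E_{\nu'}\log T$ over all triples of the complex. Multiplying the reference by the triple kernels not involving $x$ gives the same bound for $\Xi_*$, with the sum restricted to the triples containing $x$.

Compared with $L$, the additional terms come from the edges and triples containing $x'$. By \eqref{eq:tails} and Lemma \ref{lem:triples}(c), they cost at most
$$S\cdot\bar Sc_0\cdot\frac{5Q}{c}+S^2b_0\cdot\frac{6Q^5}{b_1}\le Q^{-92}.$$
All other losses total less than $Q^{-97}$.
\end{proof}

\begin{lemma}\label{lem:goodset}
There is a set $V''\subset V'$ with $\nu_0(V'')\ge3/4$ such that, for every admissible $\lambda$ supported on $V''$, the trivial tilts give $\E[\Theta_\cA L]\ge\Psi^*-2Q^{-88}$.
\end{lemma}

\begin{proof}
Let $\Theta$ be the product of the kernels not involving $x'$. Let $\bar L(x)=\E[\Theta L\mid x]/\E[\Theta\mid x]$, or $0$ if the denominator vanishes. Thus $|\bar L|\le Q^9$.

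Take any admissible $\lambda$ and trivial tilts. Removing the kernels at $x'$ shows that $\E[g\Theta_\cA]\le\E[g\Theta]$ up to a small error, for every $0\le g\le1$ not involving $x'$. Also $\E\Theta\le1$ up to a small error, and by Lemma \ref{lem:local} the marginal of $\Theta_\cA$ on $x$ is at small $L^1$ distance from $1$. Hence $\E_{x'}\Theta_\cA$ is at small $L^1$ distance from $\Theta$, and $\E[\Theta_\cA L]-\E_\lambda\bar L$ is small.

Lemma \ref{lem:copy} now gives $\E_\lambda\bar L\le\Psi^*+2Q^{-90}$ for every admissible $\lambda$. So the set of $x\in V'$ with $\bar L(x)>\Psi^*+2Q^{-90}$ has $\nu_0$-measure less than $\ee^{-U}$.

Next take $\lambda=\nu_0(\,\cdot\mid V')$. By removal, the marginals of $\Theta$ on pairs and triples are dominated by $A_e$ and $\Pi_\tau T_\tau$, up to small errors in $L^1$. Their total mass is $1$ up to a small error, so they are at small $L^1$ distance from the marginals of $\nu^2$. Lemma \ref{lem:triples} therefore gives $\E_\lambda\bar L\ge\Psi^*-Q^{-94}$. By Markov's inequality, we may take $V''=\{x\in V':\bar L(x)\ge\Psi^*-Q^{-88}\}$.
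\end{proof}

\subsection{Extending a blue clique}

\begin{lemma}\label{lem:blue}
For every poor graph $G$ and every admissible $\lambda$ supported on $V''$, we have $\lambda^2(G_0)\le1/Q$.
\end{lemma}

\begin{proof}
Suppose not, and let $\cA_G$ be the set of active slots of $G$. For a balanced pair in $G_0$ and $i\in\cA_G$, let $\chi_i$ be the indicator that $xx'v_i$ is blue, and put
$$t_i^1=\frac{\chi_i}{p_i},\qquad t_i^0=\frac{1-\chi_i/2}{m_i-p_i/2}.$$
Both satisfy the conditions on a tilt, and
\begin{equation}\label{eq:mix}
1/m_i=\theta_it_i^1+(1-\theta_i)t_i^0,\qquad\text{where }\theta_i=\frac{p_i}{2m_i}\ge\frac1{3Q^{10}}.
\end{equation}
A \emph{pattern} $\xi\in\{0,1\}^{\cA_G}$ uses the tilts $t_i^{\xi_i}$ on $\cA_G$ and trivial tilts elsewhere. We also allow the pattern $*$, in which all tilts are trivial. It is the only pattern used for pairs outside $G_0$.

Apply Lemma \ref{lem:local} for each $B$ with $|B|\le3$, choosing the worst pattern separately for each pair $(x,x')$. After discarding a set of pairs of small measure, the $L^1$ error conditional on $(x,x')$ is small for every remaining pair, every pattern, and every such $B$. For these pairs, put
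$$\mathcal L(\xi)=\frac{\E[\Theta_\cA L\mid x,x']}{\E[\Theta_\cA\mid x,x']}.$$
The denominator is $1$ up to a small error.

By Lemma \ref{lem:copy}, for each pattern the pairs with $\mathcal L(\xi)>\Psi^*+Q^{-90}$ have measure less than $\ee^{-Q}$. There are at most $2^n$ patterns, so we can discard these pairs as well. By Lemma \ref{lem:goodset} and Markov's inequality, the remaining pairs satisfy $\mathcal L(*)\ge\Psi^*-Q^{-85}$ outside a set of measure $O(Q^{-3})$. We are left with a symmetric set $E\subset G_0$, of measure at least $1/(2Q)$, whose pairs have all these properties.

Fix a pair in $E$. Each term of $L$ involves at most three slots of $\cA$. Replacing its expectation by the one under the corresponding $\Theta_B$, we see that $\Psi^*+2Q^{-90}-\mathcal L(\xi)$ differs by a small amount from a function $H(\xi)\ge0$ that is a sum of functions of at most three coordinates. Let the $\xi_i$ be independent, with $\Pr[\xi_i=1]=\theta_i$. By \eqref{eq:mix} and the bound on $\mathcal L(*)$, we have $\E_\xi H\le2Q^{-85}$. Inclusion--exclusion gives
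$$H(1,\dots,1)=\sum_{|B|\le3}\ \sum_{B'\subset B}(-1)^{|B\setminus B'|}\,\E_\xi[H\mid\xi_i=1\text{ for all }i\in B'].$$
As $H\ge0$, each conditional expectation is at most $27Q^{30}\,\E_\xi H$. Therefore
$$\mathcal L(1,\dots,1)\ge\Psi^*-Q^{-50}.$$

Apply Lemma \ref{lem:copy} to $E$ and the pattern $(1,\dots,1)$, placing $x'$ in an idle slot $j$ of $G$. The resulting state has potential at least $\Psi^*-Q^{-49}$. Almost surely $x'x\in G$. For distinct $i,i'\in\cA_G$, the triple $xx'v_i$ is blue because of the tilt, and $x'v_iv_{i'}$ is blue because its kernel is positive. So slot $j$ may be made active, with either type. Its marginal is at most $\ee^{4Q/\alpha+r}\mu$, so $\beta d_j\le5/Q$.

The coupling $\pi$ of $(x',x)$ is symmetric, and hence $W_0(\pi)+W_2(\pi)=1$. If $W_2(\pi)\ge1/2$, give $j$ type 2. Otherwise, give it type 1 and make a type 1 move there. In either case, the expected potential is at least
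$$\Psi^*-Q^{-49}+\tfrac12-5/Q-2\gamma>\Psi^*,$$
a contradiction.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm:half}.}
Let $\mu'$ be $\nu_0$ conditioned on $V''\setminus\bigcup_{i\in\cA}V_{(i)}$. This set has measure at least $3/4-Sa/Q\ge1/2$, and each of its vertices occurs in slot $0$ of a good pair. Thus $\mu'\le2\nu_0$ and $\mu'\le2\ee^{4Q/\alpha}\mu\le \ee^{\Lambda U-U}\mu$. In particular, the $\Lambda U$-thin graphs of the given cover are $U$-thin for $\mu'$.

Replace each poor graph $G$ by $G_0$ and its at most $n-2$ subgraphs $G_i$. By Lemma \ref{lem:blue}, $G_0$ is $U$-thin for $\mu'$. By Lemma \ref{lem:red}, the red $a$-cliques of $G_i$ have $(\mu')^a$-measure at most $2^a\ee^{-2U}\le \ee^{-U}$. This is the required cover. $\hfill\square$

\section{Concluding remarks}

1. The assumption of two colors enters in Lemma \ref{lem:red}. There we know only that the triples meeting both halves are not blue, and we conclude that they have the color of the two halves. With four colors, the stepping-up construction uses disjoint pairs of colors on the two kinds of mixed triples. For three colors, a lower bound of $2^{n^{c\log n}}$ is proved in \cite{CFS}. Our theorem does not cover this case, and we expect an upper bound of the form $2^{n^{(\log n)^{O(1)}}}$ there too.

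\medskip\noindent
2. It remains open whether $R_3(n)\le2^{n^{O(1)}}$. This would extend the bound of \cite{CFPSS} to all two-colorings with no loss. In our proof, the number of graphs is multiplied by $n$ in each of about $\log_2n$ rounds, and each round loses a power of that number.

\medskip\noindent
3. For fixed $s$, Theorem \ref{thm:off} leaves open whether the exponent of $n$ in $\log R_3(s,n)$ has to grow with $s$ at all.

\end{document}
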